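# On commensurability of 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that decides whether two finitely generated 3-manifold groups are abstractly commensurable. The manifolds may be reducible and may have boundary of any genus, so the result covers all finitely generated Kleinian groups. In most cases an averaging argument reduces the problem to finitely many linear programs. Manifolds glued from arithmetic pieces are more delicate, and we treat them by harmonic analysis on Bruhat–Tits trees.

## 1. Introduction

This paper solves the *commensurability problem* for 3-manifold groups. Two groups are commensurable if they have isomorphic subgroups of finite index. Informally, one cuts the two manifolds into geometric pieces, finds common covers of the pieces, and tries to fit these together. Each piece may have infinitely many essentially different common covers with another, and the difficulty is to know when to stop looking.

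For hyperbolic manifolds of finite volume the problem is well understood; see [MR, GHH]. Calegari, Sun and Wang [CSW] studied the analogous relation for fibrations, and found that rigidity is lost in the presence of essential tori. For non-geometric manifolds there are invariants and partial classifications: see [N1, CKZ] for graph manifolds and [CP, DST] for books of $I$-bundles. The closest work to ours is that of Behrstock and Neumann [BN]. They classify many of these groups up to quasi-isometry, deduce commensurability in special cases, and single out manifolds with only arithmetic pieces as the essential remaining case.

**Decision Theorem (5.1).** *There is an algorithm which, given two triangulated compact 3-manifolds, decides whether their fundamental groups are commensurable.*

No condition is placed on the boundary. By Scott's core theorem [Sc] every finitely generated 3-manifold group is of this form. Given a finite presentation of a group that is virtually a 3-manifold group, a suitable manifold can be found by search. In particular, commensurability of finitely generated Kleinian groups is decidable from finite presentations.

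A common cover is a non-negative solution of an infinite system of linear matching equations, as in Leighton's theorem on graphs [Le]. We replace an unknown solution by one supported on a computable finite set. For $I$-bundles and Seifert pieces this is done by choosing the lengths of the fibers. The arithmetic case needs a different argument:

**Arithmetic Theorem (4.1).** *Suppose two manifolds glued along tori from arithmetic hyperbolic pieces have a common finite cover. Then they have one in which the degree of every piece is at most a computable constant.*

We give no complexity bound. For manifolds with boundary, having homeomorphic finite covers is a finer relation than the one we decide.

In §2 we dispose of the geometric cases, recall a standard form for the others, and set up the matching equations. In §3 we treat the case in which every hyperbolic piece has a discrete group of symmetries; this includes all manifolds with incompressible boundary of higher genus. The Arithmetic Theorem is proved in §4. In §5 we assemble the algorithm and deal with free products.

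## 2. Commensurability

### 2.1. Basic definitions

Pass to the orientation cover and cut along spheres and discs. The group becomes a free product of finite groups, a free group, and one-ended groups. Until §5 we consider only the one-ended factors, so manifolds are oriented and irreducible, with incompressible (possibly empty) boundary.

We use the following standard algorithms.

* The decomposition along spheres and discs and the characteristic submanifold are computable [JT].
* So are the geometric types of the pieces, their hyperbolic holonomies as algebraic matrices, and the isometries between hyperbolic manifolds of finite volume [Ku, AFW1]. For geodesic boundary one passes to doubles.
* The first-order theory of the real numbers is decidable (Tarski).

By a *hyperbolic manifold* $v$ we mean one of finite volume with possibly empty totally geodesic boundary. Its group is $\Gamma_v<\mathrm{Isom}(\mathbb H^3)$. By Mostow rigidity, an isomorphism of finite-index subgroups of $\Gamma_v$ and $\Gamma_{v'}$ induced by a homeomorphism is conjugation by an isometry $g$. The *degree* of $g$ is $[\Gamma_v:\Gamma_v\cap g^{-1}\Gamma_{v'}g]$. The double cosets $\Gamma_{v'}g\Gamma_v$ of bounded degree can be listed.

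**Lemma 2.1.** *The commensurator of $\Gamma_v$ is discrete unless $v$ has no geodesic boundary and is arithmetic. If $\Gamma_v$ and $g^{-1}\Gamma_{v'}g$ lie in a discrete subgroup $\Lambda$ of the commensurator, then $g$ has degree at most $\mathrm{vol}(v')/v_0$, for an explicit constant $v_0>0$.*

*Proof.* Without boundary, the first claim is Margulis's theorem. With boundary, the commensurator is Zariski dense and preserves a proper limit set, so it is discrete.

The group generated by $\Lambda$ and the reflections in the boundary planes of the convex hull is a lattice. Its covolume is at least an explicit $v_0$ by [Me]. Hence $[\Lambda:g^{-1}\Gamma_{v'}g]\le \mathrm{vol}(v')/v_0$. ∎

### 2.2. Simple cases

The following cases are well known.

1. Seifert manifolds and $I$-bundles over closed surfaces give seven classes. They are represented by $\mathbb Z^2$, $\mathbb Z^3$, $F_2\times\mathbb Z$, and cocompact lattices in $\mathbb H^2$, $\mathbb H^2\times\mathbb R$, Nil and $\widetilde{\mathrm{SL}}_2$.
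2. Sol manifolds are classified by the quadratic field of the monodromy.
3. Arithmetic hyperbolic manifolds are recognized and classified by their invariant trace data and quaternion algebras [MR].
4. For the other hyperbolic manifolds, with no annular cusps, Lemma 2.1 leaves a finite search.

### 2.3. Standard form

Every remaining manifold has a finite cover that is cut by a non-empty family of essential annuli and tori into *pieces* of four kinds. The copies of the cutting surfaces in the boundary of a piece are its *sides*.

* **(H)** A hyperbolic manifold. Its sides are its rank one cusps and some of its rank two cusps. The other cusps are *free*.
* **(I)** A product $F\times I$, with $F$ oriented of positive genus. Its sides are the annuli $\partial F\times I$.
* **(S)** A product $F\times S^1$, with $F$ oriented of positive genus. Its sides are tori and vertical annuli. It is *full* if every boundary torus is a side.
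* **(A)** A product $F\times S^1$, with $F$ a disc or annulus, having $k\ge1$ vertical annular sides and at most one torus side.

Pieces of kinds (S) and (A) are *Seifert*. Each annulus has a Seifert piece on exactly one side, and Seifert pieces meeting along a torus have different fibers there. We call this *standard form*.

To obtain it, cut along the frontier of the characteristic submanifold [JS, Jo]. The group induces the full profinite topology on each piece; apply [WZ] to the double, together with subgroup separability of geometric pieces [AFW2]. So we may pass to a cover in which all bundles are products as above. Now collapse the collars $T^2\times I$ without annular sides and the collars of annuli. Finally, thicken each annulus that meets no Seifert piece to a piece of kind (A). Such a cover can be found by search, and its finite covers are again in standard form.

**Theorem 2.2 (Johannson [Jo]).** *Let $M,M'$ be in standard form. An isomorphism between finite-index subgroups of $\pi_1M$ and $\pi_1M'$ induces an equivariant isomorphism of Bass–Serre trees that preserves the kinds of pieces. On hyperbolic pieces it is induced by homeomorphisms, and hence by isometries.*

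We call such an isomorphism a *correspondence*.

### 2.4. Matching equations

For a side $e$, let $\bar e$ be the side glued to it. Put $H_e=H_{\bar e}=\pi_1(e)$ and $V_e=H_e\otimes\mathbb Q$. A *type* is a triple $\varepsilon=(e,e',A)$, where $A:V_e\to V_{e'}$ is an isomorphism. Write
$$\bar\varepsilon=(\bar e,\bar e',A),\qquad |A|=|\det A|,\qquad L_\varepsilon=H_e\cap A^{-1}H_{e'}.$$

A *local correspondence* $Y$ from a piece $v$ to a piece $v'$ consists of finite covers of both, an isomorphism of their groups, and a bijection of their sides compatible with it. Let $n_Y$ be its degree over $v$. Each side $t$ of $Y$ has a type $(e,e',A)$. If it has degree $d_t$ over $e$, it has degree $|A|d_t$ over $e'$.

The *weight* $\omega_Y(\varepsilon)$ is the sum of $d_t$ over the sides of type $\varepsilon$. We call $Y$ *tight* if every side of type $\varepsilon$ has group exactly $L_\varepsilon$.

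**Lemma 2.3.** *Let $\omega\ne0$ be a finite non-negative real combination of weights of tight local correspondences from pieces of $M$ to pieces of $M'$. If*
$$\omega(\varepsilon)=\omega(\bar\varepsilon)\quad\text{for all }\varepsilon,\tag{2.1}$$
*then $\pi_1M$ and $\pi_1M'$ are commensurable. If $\omega(\varepsilon)=\rho(e)\,\omega(\bar\varepsilon)$, with $\rho(e)>0$ depending only on $e$, then (2.1) holds after rescaling the coefficients.*

*Proof.* The equations (2.1) are rational, so we may take integer coefficients. There are then equally many sides of types $\varepsilon$ and $\bar\varepsilon$, all with group $L_\varepsilon$. Pair them. The resulting graph of groups describes both a finite cover of $M$ and a finite cover of $M'$; take a component.

For the second claim, let $n_v$ be the total degree over $v$. Summing over the types at a side $e$ joining $v$ to $w$ gives $n_v=\rho(e)n_w$. So every $n_v$ is positive. Divide the coefficients over $v$ by $n_v$. ∎

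For a non-hyperbolic piece put $\chi_v=-\chi(F)$. If $v$ is Seifert, let $f_v$ be its fiber. A *state* from $v$ to $v'$ consists of the data in the following table. It has a modulus $\kappa$ and a set of admissible types.

| kind | data | $\kappa$ | admissible types |
|---|---|---|---|
| (I) | $\delta=\pm1$ | $\chi_v/\chi_{v'}$ | $\det A$ has sign $\delta$ |
| (S) | $r\in\mathbb Q^*$, and $\delta=\pm1$ if full | $\lvert r\rvert\chi_v/\chi_{v'}$ | $Af_v=rf_{v'}$; if full, $\det A$ has sign $\delta$ |
| (A) | a rational isomorphism $B$ of the groups with $Bf_v=rf_{v'}$ | $\lvert B\rvert$ | $A$ is a restriction of $B$ |

Signs refer to boundary orientations, and full pieces are matched only with full pieces. For a torus side of a piece of kind (S), let $s_e\in H_e$ be the boundary of the section $F$. Define $c(\varepsilon)$ by $As_e\in\mathbb Q s_{e'}+c(\varepsilon)f_{v'}$.

A finitely supported $\omega\ge0$ on the admissible types is *balanced* if, for some $n$ and all sides $e$ of $v$ and $e'$ of $v'$,
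$$\sum_{e',A}\omega(e,e',A)=n,\qquad \sum_{e,A}|A|\,\omega(e,e',A)=\kappa n,\tag{2.2}$$
and, in the full case, $\sum\omega(\varepsilon)c(\varepsilon)=0$. In kind (A), summing (2.2) over the annuli gives $\kappa=|r|k_v/k_{v'}$ when $\omega\neq0$.

**Lemma 2.4.** *A local correspondence of non-hyperbolic pieces has a state for which its weight is balanced. Conversely, a multiple of any rational balanced $\omega$ is a sum of weights of tight local correspondences.*

*Proof.* In kind (S) the isomorphism preserves the center. If the fiber of $Y$ has degrees $a,a'$, then $|r|=a'/a$. Comparing Euler characteristics of bases shows that the degree over $v'$ is $\kappa n_Y$. In kinds (I) and (A) this is clear, and (2.2) follows.

In kind (I) and in the full case, the isomorphism of base groups preserves all boundary subgroups. It is therefore induced by a homeomorphism, which defines $\delta$. In the full case $\sum_t d_ts_{e(t)}$ bounds the preimage of the section. Projecting to $v'$ and taking the coefficient of $f_{v'}$ gives $\sum\omega c=0$.

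For the converse, multiply $\omega$ so that $n$, $\kappa n$ and the numbers $\mu(\varepsilon)=\omega(\varepsilon)/[H_e:L_\varepsilon]$ are sufficiently divisible integers. We use [N2, Lemma 3.2]: an oriented surface $F$ of positive genus has a connected cover of degree $d$ with prescribed boundary degrees, provided the prescribed number of circles has the parity of $d\chi(F)$.

In kind (I), take covers of the two bases with $\mu(\varepsilon)$ circles of each type. They have the same Euler characteristic, so they are homeomorphic in the required way.

In kind (S), write $|r|=a'/a$ in lowest terms. For a torus type, $L_\varepsilon$ has a basis $af_v$, $\lambda=js_e+\phi f_v$ with $j>0$, and
$$A\lambda=\pm j's_{e'}+\phi'f_{v'},\qquad \phi'=jc(\varepsilon)+r\phi .$$
Take $\mu(\varepsilon)$ copies of $\lambda$, and change the individual $\phi$ by multiples of $a$ so that their total is zero. Take covers $\tilde F,\tilde F'$ of the bases, of degrees $n/a$ and $\kappa n/a'$, with boundary degrees $j,j'$ over the torus sides and $1$ elsewhere. They have the same Euler characteristic.

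In the full case they are homeomorphic as before, and $\sum\phi'=a^{-1}\sum\omega c=0$. Otherwise the circles over torus sides are part of a free basis of each group, so some isomorphism matches them with the required signs. In both cases $\phi,\phi'$ extend to homomorphisms $\pi_1\tilde F\to\mathbb Z$. Writing $\gamma\mapsto\gamma'$ for the isomorphism, the maps
$$(\gamma,i)\mapsto(\gamma,\phi(\gamma)+ai),\qquad(\gamma,i)\mapsto(\gamma',\phi'(\gamma)+rai)$$
embed $\pi_1\tilde F\times\mathbb Z$ in the two groups. By (2.2) the lifts of the annuli can be paired according to $\mu$.

In kind (A), use the subgroup $\pi_1v\cap B^{-1}\pi_1v'$. Every bijection between the lifts of the annuli gives a tight local correspondence. Spreading $\omega$ evenly over pairs of lifts gives a multiple of a doubly stochastic matrix, and Birkhoff's theorem applies. ∎

For hyperbolic pieces a *state* is an isometry $g$ of finite degree that takes sides to sides and free cusps to free cusps. The group $\Gamma_v\cap g^{-1}\Gamma_{v'}g$ defines a tight local correspondence $Y_g$. Fix a parabolic point $c_e$ for each cusp $e$. If $gc_e=c_{e'}$, conjugation by $g$ gives a map $V_e\to V_{e'}$, the *derivative* of $g$.

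Let $\mathcal G(v,v')$ and $\mathcal G(e,e')$ be the sets of states and of maps $A$ that occur in correspondences among $M$ and $M'$, in any of the four directions. Correspondences can be inverted, composed and conjugated, so these sets form groupoids. Clearly $\mathcal G(e,e')=\mathcal G(\bar e,\bar e')$. We call the connected components of the groupoids *colors*.

For hyperbolic $v$ put $\Lambda_v=\mathcal G(v,v)\supset\Gamma_v$, and let $W_e$ be the centralizer of $H_e$ in $\Lambda_v$. At such a piece $\mathcal G(e,e')$ is the set of derivatives of elements of $\mathcal G(v,v')$.

**Lemma 2.5.** *Let $\Phi\ge0$ be a function on the double cosets in $\mathcal G(v,v')$ with finite support, and let $\omega=\sum\Phi(g)\omega_{Y_g}$. If $g\in\mathcal G(v,v')$ takes $c_e$ to $c_{e'}$ with derivative $A$, then*
$$\omega(e,e',A)=|A|^{-1}\sum_{u\in W_e/H_e}\Phi(gu).$$

*Proof.* The sides of this type correspond to $H_{e'}\backslash gW_e/H_e=W_e/L^+$, where $L^+=H_e+A^{-1}H_{e'}$. Each has degree $[H_e:L_\varepsilon]=[L^+:H_e]/|A|$. ∎

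## 3. The discrete case

In this section $\pi_1M$ and $\pi_1M'$ are commensurable and every $\Lambda_v$ is discrete. By Lemma 2.1 the hyperbolic states in $\mathcal G$, and their derivatives, come from a computable finite list. The fiber ratios $r$ may still be unbounded.

### 3.1. Lengths of fibers

The *skeleton* of a type is defined as follows. If the side meets a hyperbolic piece, it is the type itself. Otherwise it consists of $(e,e')$ and the signs of the fiber ratios of the one or two adjacent Seifert pieces.

The skeleton of a non-hyperbolic state consists of $(v,v')$, the sign of $r$, and $\delta$, as far as these are defined. The exception is a piece of kind (A) with a torus side, where it is the skeleton of that side. Skeleta of a state and of a type are *compatible* if they agree on the data they share. The skeleta of elements of $\mathcal G$ form finite groupoids $\bar{\mathcal G}$.

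Assign a length $x_v>0$ to each Seifert fiber. Define $\mathrm{vol}(v)$ to be $\chi_v$, $\chi_vx_v$ or $k_vx_v$ in kinds (I), (S), (A) respectively. For a side $e$ of a Seifert piece $v$, with neighbor $w$, put
$$\mathrm{area}(e)=\mathrm{area}(\bar e)=\begin{cases}x_v& e\text{ an annulus},\\ x_vx_w/|f_v\wedge f_w| & e\text{ a torus, } w\text{ Seifert},\\ x_v^2/\beta_e& e\text{ a torus, }w\text{ hyperbolic}.\end{cases}$$
Here $\beta_e$ is the squared length of $f_v$ on the cusp torus of area one. In the last case $A$ is a similarity, so $|A|\beta_e=r^2\beta_{e'}$.

At a side of a full piece, choose $t_e\in\mathbb R$ so that $s_e+t_ef_v$ is parallel to $f_w$ if $w$ is Seifert, and orthogonal to $f_v$ if $w$ is hyperbolic. Put $E_v=\sum_e t_e$. The types we use preserve these directions, so $c(\varepsilon)=\delta|A|t_{e'}/r-rt_e$. Given (2.2), the condition $\sum\omega c=0$ therefore becomes
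$$\delta E_{v'}/\chi_{v'}=|r|E_v/\chi_v.\tag{3.1}$$

For a side $e$ of a non-hyperbolic piece $v$, and $\sigma\in\bar{\mathcal G}(v,v')$, put
$$J(e,\sigma)=\frac1{\mathrm{vol}(v')}\sum_{e'\text{ at }v'}m(e,e',\sigma)\,\mathrm{area}(e'),$$
where $m(e,e',\sigma)$ is the number of elements of $\bar{\mathcal G}(e,e')$ compatible with $\sigma$. Call $x$ *equitable* if:

1. $|r|x_{v'}=x_v$ for every skeleton in $\bar{\mathcal G}$ of a side joining a Seifert piece $v$ to a hyperbolic piece;
2. $\delta x_{v'}E_{v'}/\chi_{v'}=x_vE_v/\chi_v$ for every skeleton in $\bar{\mathcal G}$ of a full piece;
3. $J(e,\sigma)$ does not depend on $\sigma$.

These equations are linear in $x$, have algebraic coefficients, and depend only on $\bar{\mathcal G}$. Condition 3 is a weighted form of the bisimilarity of [BN].

If $x$ is rational and equitable, each skeleton has a unique *isometric* representative, with $|r|=x_v/x_{v'}$ for every fiber involved. The one exception to uniqueness is a piece $T^2\times I$ with no torus side. There we fix any $B$ with this $r$ and with $|B|=|r|k_v/k_{v'}$.

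**Theorem 3.1.** *There is a positive rational equitable $x$. For any such $x$, equation (2.1) has a non-zero solution using only the hyperbolic states in $\mathcal G$ and isometric states and types.*

### 3.2. Proof of Theorem 3.1

*Existence.* Choose a finite collection $\mathcal C$ of correspondences in which every element of $\bar{\mathcal G}$ occurs. Let $n$ denote its total degree over $M$ or $M'$, as appropriate. On functions on the Seifert pieces define
$$(Qx)_v=\frac1n\sum_{Y:v\to v'}n_Y|r_Y|\,x_{v'},$$
summing over the local correspondences of $\mathcal C$. On each color this is a positive rational matrix. Let $x$ be a Perron–Frobenius eigenvector on each color, and put $\tau(Y)=|r_Y|x_{v'}/x_v$.

Suppose $v$ meets a hyperbolic piece, or is full with $E_v\ne0$. Then $|r|=1$ on $\mathcal G(v,v)$: in the first case $|r|$ takes finitely many values, and in the second we have (3.1). So $|r|$ is a coboundary on the color of $v$. By uniqueness of the eigenvector, $\tau=1$ there and the eigenvalue is $1$. This gives conditions 1 and 2.

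Now fix $e$ and $\sigma:v\to u$. Let $Y:u\to u'$ be a local correspondence of $\mathcal C$, with skeleton $\sigma_Y$. Let $t$ be a side of $Y$, of type $(e_1,e_2,A)$. Composition with this type shows that $m(e,e_1,\sigma)=m(e,e_2,\sigma_Y\sigma)$. The definitions of area and volume give
$$\frac{|A|\,\mathrm{area}(e_2)}{\kappa\,\mathrm{vol}(u')}=\frac{\mathrm{area}(e_1)}{\mathrm{vol}(u)}\,\tau_t,$$
where $\tau_t$ is the value of $\tau$ on the piece across $t$ if that piece is Seifert, and $\tau_t=1$ otherwise. By (2.2),
$$n_Y\,J(e,\sigma_Y\sigma)=\frac1{\mathrm{vol}(u)}\sum_t m(e,e_1,\sigma)\,\mathrm{area}(e_1)\,d_t\tau_t .$$

Sum over $Y$. For each $e_1$ of the color of $e$, the sum of $d_t\tau_t$ over the sides above $e_1$ is $n\lambda$. Here $\lambda$ is the eigenvalue of $Q$ on the color of the neighbor across $e$, or $1$ if that neighbor is not Seifert. Hence
$$\sum_Y\frac{n_Y}{n}J(e,\sigma_Y\sigma)=\lambda J(e,\sigma).$$
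So $J(e,\cdot)$ is a positive eigenvector of a positive stochastic matrix. It is therefore constant, and $\lambda=1$. This gives condition 3. Every Seifert piece has a neighbor, so all the eigenvalues are $1$, and $x$ can be taken rational.

*The solution.* Let $x$ be any positive rational equitable vector, and write $J_e=J(e,\sigma)$. Composition shows that $J_e$ depends only on the color of $e$. Isometric types satisfy $|A|\,\mathrm{area}(e')=\mathrm{area}(e)$. Isometric states satisfy $\kappa\,\mathrm{vol}(v')=\mathrm{vol}(v)$; for a piece of kind (A) with a torus side, this is condition 3 at that side.

For each $\sigma\in\bar{\mathcal G}(v,v')$ with $v$ in $M$ and $v'$ in $M'$, put
$$\omega_\sigma(e,e',A)=\mathrm{area}(e')/J_e$$
on the isometric types whose skeleta lie in $\bar{\mathcal G}$ and are compatible with $\sigma$. The first sum in (2.2) is $\mathrm{vol}(v')$. The second is $\mathrm{vol}(v)J(e',\sigma^{-1})/J_{e'}=\kappa\,\mathrm{vol}(v')$. Condition 2 gives (3.1). So $\omega_\sigma$ is balanced. The balanced weights form a rational cone, so Lemma 2.4 applies.

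The number of $\sigma$ compatible with a given type at $e$ depends only on $e$. Thus $\sum_\sigma\omega_\sigma$ has the form $b(e)/|A|$ with $b(e)>0$. At a hyperbolic piece take $\Phi=1$ in Lemma 2.5; this use of counting measure is familiar from Leighton-type theorems such as [SW]. The weight is $[W_e:H_e]/|A|$, which has the same form. The second part of Lemma 2.3 completes the proof. ∎

The same eigenvector gives a fact needed in §5; for homeomorphic covers it is due to Yu and Wang [YW].

**Corollary 3.2.** *If $M$ is in standard form, isomorphic finite-index subgroups of $\pi_1M$ have the same index.*

*Proof.* If there is a piece of kind (H) or (I), compare hyperbolic volumes or Euler characteristics. Otherwise, run the argument above on $M$ alone. Let $\mathcal C$ consist of the given correspondence and a collection closed under inversion, with total degrees $n,n'$. Since $Qx=x$,
$$n'\sum_v\mathrm{vol}(v)=\sum_Y\kappa n_Y\mathrm{vol}(v')=\sum_Yn_Y\tau(Y)\mathrm{vol}(v)=n\sum_v\mathrm{vol}(v).\qquad∎$$

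## 4. The arithmetic case

The double of an arithmetic manifold $v$ along its cusps shows what is different here. Every $Y_g$ can be doubled, so $\Lambda_v$ is the whole commensurator and contains states of arbitrarily large degree.

**Theorem 4.1.** *Suppose all pieces of $M$ and $M'$ are arithmetic. One can compute $B_0$ such that, if the groups are commensurable, (2.1) has a non-zero solution using only states of degree at most $B_0$.*

The proof is completed in §4.4.

### 4.1. Flexible primes

Passing to finite covers as in §2.3, we may assume that each arithmetic $\Gamma_v$ lies in $\mathrm{PSL}_2(\mathcal O_v)$. Here $\mathcal O_v$ is the ring of integers of an imaginary quadratic field $K_v$. Orientation-preserving states then lie in $\mathrm{PGL}_2(K_v)$, and in this section we use only those.

Let $U^\pm$ be the upper and lower unipotent groups. Choose $N_0$ with $U^\pm(N_0\mathcal O_v)\subset\Gamma_v$ for all such $v$. Choose $N$ divisible by $N_0^2$, by the discriminants, and by the index of each $H_e$ in the unipotent stabilizer of $c_e$ in $\mathrm{PSL}_2(\mathcal O_v)$.

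Each prime $\mathfrak P$ of $K_v$ has a completion $k$ and a Bruhat–Tits tree, with a base vertex $o$ fixed by $\Gamma_v$. Call $\mathfrak P$ *flexible* if $\Lambda_v$ has unbounded orbits on this tree. Put $D_e=\mathcal G(e,e)\subset K_v^*$.

**Lemma 4.2.**

1. *If $\mathfrak P$ is not flexible, then $d(o,go)\le2\,\mathrm{ord}_{\mathfrak P}N_0$ for all $g\in\mathcal G(v,v')$, and $D_e$ consists of $\mathfrak P$-units.*
2. *If $\mathfrak P$ is flexible, the closure of $\Lambda_v$ in $\mathrm{PGL}_2(k)$ contains $\mathrm{PSL}_2(k)$. Each $D_e$ has an element whose divisor is a non-zero multiple of $\mathfrak P$. Moreover $\Lambda_v$ contains the image of the level $N$ congruence subgroup of $\mathrm{SL}_2(\mathcal O_v[1/\mathfrak P])$.*

*Proof.* (1) The group $\Lambda_v$ fixes a point $z$ of the tree, and $\Lambda_{v'}$ fixes $gz$. A point fixed by both groups $U^\pm(N_0\mathcal O_v)$ lies within $\mathrm{ord}_{\mathfrak P}N_0$ of $o$. An element with non-unit derivative would be a translation.

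(2) Let $J$ be the intersection of the adelic closure of $\Lambda_v$ with the factor $\mathrm{PSL}_2(k)$. It contains open subgroups of $U^\pm(k)$, so it is open. It is normalized by the unbounded group $\Lambda_v$, so it is not compact. Hence $J=\mathrm{PSL}_2(k)$ by a theorem of Tits [Pr].

Let $\Lambda'$ be the subgroup of $\Lambda_v$ fixing $o$ at all other primes. Its closure at $\mathfrak P$ still contains $\mathrm{PSL}_2(k)$. For any cusp $c$, it is a finite union of sets $\Gamma_vg_i\,\mathrm{Stab}_{\Lambda'}(c)$. The Busemann function of $c$ is unbounded on $\Lambda' o$, so some element of this stabilizer shifts the horospheres at $c$. Its derivative has the required divisor.

Taking $c=0,\infty$ gives $U^\pm(N_0\mathcal O_v[1/\mathfrak P])\subset\Lambda_v$. These groups generate a group containing the congruence subgroup of level $N_0^2$. This is the theorem of Vaserstein and Liehl [Va, Li], since the relative $SK_1$ vanishes once a finite prime is inverted [BMS]. ∎

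**Proposition 4.3.** *For any $M,M'$ in standard form with commensurable groups, either every $\Lambda_v$ is discrete, or every piece is arithmetic and has a flexible prime.*

*Proof.* Suppose $\Lambda_v$ is not discrete. Then $v$ is arithmetic by Lemma 2.1. It has a flexible prime, since otherwise Lemma 4.2(1) bounds the degrees of its states. So at each side $e$ of $v$ there is a similarity $A\in\mathcal G(e,e)$ with $|A|\ne1$.

If the neighbor $w$ is hyperbolic, $\Lambda_w$ has a parabolic and a loxodromic with a common fixed point, so it is not discrete. If $w$ is Seifert, then $|A|=r^2$ for a state from $w$ to itself, and this state has $\kappa=|r|$. In kind (A) we also have $\kappa=|A|$. In kind (S), sum the identity $|A|/\beta_{e'}=r^2/\beta_e$ over the tori facing hyperbolic pieces; by (2.2) this gives $\kappa=r^2$. Either way $|r|=1$, a contradiction. The claim follows by connectedness. ∎

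Assume from now on the second alternative. After passing to double covers, the pieces can be labeled black and white so that neighbors differ. We restrict $\mathcal G$ to correspondences that preserve orientation and labels. For one of the four ways to orient and label $M'$, it still joins $M$ to $M'$; we take the largest bound over the four.

Both neighboring fields act on $V_e$. If their images in $\mathrm{End}(V_e)$ agree for every $e$, let $K_0$ be the common field, embedded by the identity at black pieces and by conjugation at white ones. Otherwise let $K_0=\mathbb Q$. In both cases $K_0$ acts on $V_e$ in the same way from its two sides, and all derivatives are $K_0$-linear.

The group $D_e$ lies in both neighboring fields, so it is rational when they differ. By Lemma 4.2 and connectedness, the flexible primes of every piece are the primes above one set $\mathcal P$ of primes of $K_0$. Moreover each member of $\mathcal P$ is *non-split*, meaning that it has a single prime above it in every $K_v$.

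### 4.2. Kernels

Fix a non-split prime $\mathfrak p$ of $K_0$, of residue characteristic $p$. Each piece has a group $G_v=\mathrm{PGL}_2(k)$ and a tree $T_v$ of valence $q_v+1$, where $q_v\in\{p,p^2\}$. For a vertex $z$ and an end $\xi$ put
$$\langle z,\xi\rangle=\lim_{z'\to\xi}\big(d(o,z')-d(z,z')\big),\qquad P(z,\xi)=q_v^{\langle z,\xi\rangle}.$$

The completion $V_{e,\mathfrak p}$ is the unipotent group of $c_e$. Give it the Haar measure in which the closure of $H_e$ has mass one; this is the same for $e$ and $\bar e$. The stabilizer of $z$ in it has mass $a_e(z)=a_eP(z,c_e)$, where $a_e$ is a power of $p$, and $a_e=1$ if $\mathfrak p\nmid N$. If $gc_e=c_{e'}$ and the derivative $A$ has Jacobian $|A|_{\mathfrak p}$, then
$$a_{e'}(gz)=|A|_{\mathfrak p}\,a_e(z).\tag{4.1}$$

A *coloring* is an equivalence relation on pieces and sides such that equivalent pieces have the same field and label, equivalent sides lie on equivalent pieces, and $e\sim e'$ implies $\bar e\sim\bar e'$. There are finitely many colorings.

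**Definition 4.4.** A *kernel* is a family of functions $\Phi_{vv'}\ge0$ on $G_v$, for $v\sim v'$, that are locally constant, compactly supported and constant on double cosets $\Gamma_{v'}g\Gamma_v$. We require constants $\rho_e>0$ such that
$$\int_{V_{e,\mathfrak p}}\Phi_{vv'}(gu)\,du=\rho_e\int_{V_{e,\mathfrak p}}\Phi_{ww'}(\bar gu)\,du$$
whenever $e\sim e'$, and $g,\bar g$ take $c_e,c_{\bar e}$ to $c_{e'},c_{\bar e'}$ with the same Jacobian. Here $w,w'$ are the neighbors across $e,e'$. The kernel has *depth at least* $D$ if for each $v$ there is $d_v\ge D$ such that $\Phi_{vv'}(g)>0$ whenever $d(o,go)\in\{d_v,d_v+1\}$.

**Proposition 4.5.** *There is an algorithm which, given a coloring, $\mathfrak p$ and $D$, either constructs a kernel of depth at least $D$ or reports failure. It succeeds if $\mathfrak p\nmid N$. It also succeeds if the coloring is that of $\mathcal G$ and $\mathfrak p\in\mathcal P$.*

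### 4.3. Proof of Proposition 4.5

*Step 1: a module of signed kernels.* Let $s$ be a real parameter. Put $y=p^{s-1/2}$, $X_v=q_v^{s-1/2}$ and $\mathcal R=\mathbb R[y+y^{-1}]$. For a finitely supported $\Gamma_v$-invariant function $m$ on the vertices of $T_v$, put
$$\hat m(s,\xi)=\sum_zm(z)P(z,\xi)^s,\qquad m[e](s)=a_e^s\,\hat m(s,c_e).$$
The adjacency operator $\Delta$ multiplies both by $q_v^{1/2}(X_v+X_v^{-1})$. Accordingly we let $X_v+X_v^{-1}$ act as $q_v^{-1/2}\Delta$. An element of $\mathcal R$ then acts directly if $q_v=p$; if $q_v=p^2$, we use its even part.

Let $R\ge1$ be at least the order of $N$ at the primes above $\mathfrak p$. The closure of $\Gamma_v$ permutes transitively the children of any vertex at distance at least $R$ from $o$. So if $m$ has support of radius greater than $R$, subtracting some $\Delta m'$ reduces the radius. Hence these functions are generated over $\mathbb R[\Delta]$ by the indicators of the orbits in the ball of radius $R$. List these indicators, for all $v$, as $m_1,m_2,\dots$.

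A *tensor* is a formal sum $\Psi=\sum f_{ij}\,m_i\otimes m_j$, over pairs on equivalent pieces, with $f_{ij}\in\mathcal R$. For $v\sim v'$, summing over $m_i$ on $v$ and $m_j$ on $v'$, define
$$\Phi_\Psi(g)=\sum_{i,j}\sum_z(f_{ij}m_i)(z)\,m_j(gz),$$
$$\Psi[e,e']=\sum_{i,j} f_{ij}\,m_i[e](1-s)\,m_j[e'](s),\qquad \Psi^\sharp(\xi,\xi')=\sum_{i,j} f_{ij}\,\hat m_i(s,\xi)\,\hat m_j(s,\xi').$$
The last two are Laurent polynomials in $y$. Only the first $R$ steps of $\xi,\xi'$ matter, so we regard $\Psi^\sharp$ as a finite vector.

By (4.1), the set of $u$ with $guz=z'$ has mass $a_e(z)$ if $a_{e'}(z')=|A|_{\mathfrak p}a_e(z)$, and is empty otherwise. Therefore $\int\Phi_\Psi(gu)\,du$ is the coefficient of $|A|_{\mathfrak p}^{\,s}$ in $\Psi[e,e']$. When $q_v=p^2$, the odd parts of the $f_{ij}$ do not contribute to this coefficient, since $|A|_{\mathfrak p}\in(a_{e'}/a_e)q_v^{\mathbb Z}$.

Thus $\Phi_\Psi$ satisfies the equations of Definition 4.4 whenever $\Psi$ lies in the $\mathcal R$-module
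$$\mathcal S_\rho=\{\Psi:\ \Psi[e,e']=\rho_e\Psi[\bar e,\bar e']\text{ for all }e\sim e'\}.$$
Consider the following condition.

> $(\star)$ There are $\rho_e>0$ such that, for each $y_0>0$, some $\Psi\in\mathcal S_\rho$ has all entries of $\Psi^\sharp$ positive at $y_0$.

The module $\mathcal S_\rho$ is the kernel of a polynomial matrix of known size and degree, so it has generators of computably bounded degree [He]. Hence $(\star)$ is a first-order sentence about real numbers, and is decidable. If it is false, we report failure. If $\mathfrak p\nmid N$ it is true: take $1_o\otimes1_o$ on every pair of equivalent pieces.

*Step 2: positive coefficients.* Assume $(\star)$, with $\rho$ algebraic. This step is the one-variable case of the theorem of Einsiedler, Mouat and Tuncel [EMT]. Let $\mathcal N$ be the $\mathbb R[y^{\pm1}]$-module spanned by the $\Psi^\sharp$ with $\Psi\in\mathcal S_\rho$.

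Some $\Theta_\infty\in\mathcal N$ is positive for all large $y$. Otherwise Gordan's alternative over the ordered field $\mathbb R(y)$ gives a non-zero vector, non-negative for large $y$ and orthogonal to $\mathcal N$, contradicting $(\star)$. Likewise some $\Theta_0$ is positive for small $y$. Say they are positive on $[l,\infty)$ and $(0,1/l]$, with $l>1$.

By a partition of unity and polynomial approximation, some $\Theta_1\in\mathcal N$ is positive on $[1/(3l),3l]$. For large $j$,
$$\Theta_1+(y/2l)^j\Theta_\infty+(2ly)^{-j}\Theta_0$$
is positive on $(0,\infty)$. Multiply it by a large power of $1+y$. By Pólya's theorem we obtain
$$\Theta=\sum_i h_i\Psi_i^\sharp,\qquad h_i\in\mathbb R[y^{\pm1}],\quad\Psi_i\in\mathcal S_\rho,$$
whose entries have non-negative coefficients, all positive on a common interval of four exponents. Such a $\Theta$ exists with algebraic coefficients, so it can be found by search.

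*Step 3: a positive kernel.* Put $c_q(X)=(1-q^{-1}X^{-2})/(1-X^{-2})$. For $j\ge1$, the polynomial $c_q(X)X^j+c_q(X^{-1})X^{-j}$ acts as $q^{-j/2}$ times summation over the sphere of radius $j$. Call this operator $S_j$.

Let $d=d(o,go)$, and choose ends $\xi$ beyond $g^{-1}o$ and $\xi'$ beyond $go$. If $z,z'$ lie within $R$ of $o$ and $d>2R$, then
$$d(gz,z')=d-\langle z,\xi\rangle-\langle z',\xi'\rangle .$$
So for generators $m,m'$ and $j>4R$,
$$\sum_z(S_jm)(z)\,m'(gz)=q^{-d/2}\,[X^d]\big(X^j\,\hat m(s,\xi)\,\hat m'(s,\xi')\big),\tag{4.2}$$
where $[X^d]$ extracts a coefficient. Both sides vanish if $d\le 2R$.

Now put $c(y)=(1-p^{-2}y^{-4})/(1-y^{-2})$. Then $c=b_v\,c_{q_v}(X_v)$, where $b_v=1+p^{-1}y^{-2}$ if $q_v=p$ and $b_v=1+y^{-2}$ if $q_v=p^2$. The tensor
$$\Psi=\sum_i\big(h_i(y)c(y)y^j+h_i(y^{-1})c(y^{-1})y^{-j}\big)\Psi_i$$
lies in $\mathcal S_\rho$, since the poles at $y=\pm1$ cancel. For large $j$, (4.2) gives
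$$\Phi_\Psi(g)=q_v^{-d/2}\,[X_v^d]\big(b_v\,y^j\,\Theta(\xi,\xi')\big).$$
So $\Phi_\Psi$ is a kernel, and its depth is at least $D$ when $j$ is large.

*Step 4: flexible primes satisfy $(\star)$.* Choose a finite collection $\mathcal C$ of correspondences, closed under inversion, with a side over every pair $e\sim e'$. Let $n_v$ be its degree over $v$. For each local correspondence $Y$ over $v$, with state $g_Y$ and group $\Gamma_Y<\Gamma_v$, list the elements $h=g_Y\gamma$ for $\gamma\in\Gamma_Y\backslash\Gamma_v$. Summing over this list, define
$$(Cm)_v(z)=\frac1{n_v}\sum_hm_{v'}(hz),\qquad(\mathsf L_s\phi)_v(\xi)=\frac1{n_v}\sum_hP(h^{-1}o,\xi)^s\phi_{v'}(h\xi).$$
Here $\phi$ is a family of continuous $\Gamma_v$-invariant functions on the $\partial T_v$. These form a finite-dimensional space, because the closure of $\Gamma_v$ is open. We have $\widehat{Cm}=\mathsf L_s\hat m$.

Put $\phi[e]=a_e^s\phi(c_e)$. Grouping the $h$ by the sides $t$ of $\mathcal C$ over $e$ and using (4.1) gives
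$$(\mathsf L_s\phi)[e]=\sum_{e'}\mathsf C_s(e,e')\phi[e'],\qquad \mathsf C_s(e,e')=\frac1{n_v}\sum_{t\text{ over }(e,e')}d_t\,|A_t|_{\mathfrak p}^{-s}.$$
The matrix $\mathsf C_s$ is positive on each color, and $\mathsf C_s(e,e')=\mathsf C_s(\bar e,\bar e')$.

Since $\mathfrak p$ is flexible, the cusps of each color at $v$ are dense in $\partial T_v$. Hence the matrix of $\mathsf L_s$ is positive on each color $\alpha$ of pieces. Since $\mathcal C$ is closed under inversion, the change of variable $\xi\mapsto h\xi$ shows that $\mathsf L_s$ and $\mathsf L_{1-s}$ are adjoint for the pairing $\sum_vn_v\mathrm{vol}(v)\int\phi_v\psi_v$, where the integral uses visual measure from $o$. In particular they have the same characteristic polynomial on $\alpha$.

The Perron–Frobenius projection on $\alpha$ is therefore $\Pi_s(\mathsf L_s)$, for a polynomial $\Pi_s=\Pi_{1-s}$ depending continuously on $s$. Apply $\Pi_s(C)$ to the family $(1_o)_{v\in\alpha}$, and call the result $m^{(s)}$. Its transforms at $s$ and $1-s$ are positive eigenvectors $w_s$ and $w_{1-s}$ of $\mathsf L_s$ and $\mathsf L_{1-s}$.

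On a color $\gamma$ of sides, both $e\mapsto w_s[e]$ and $e\mapsto w_s[\bar e]$ are positive eigenvectors of $\mathsf C_s$. Hence
$$w_s[e]=\theta_\gamma(s)\,w_s[\bar e].$$
It remains to remove the dependence of this factor on $s$. Put $\phi_s=\log\big(w_sw_{1-s}/(w_0w_1)\big)$. For $e\in\gamma$,
$$\phi_s(c_e)-\phi_s(c_{\bar e})=\log\frac{\theta_\gamma(s)\theta_\gamma(1-s)}{\theta_\gamma(0)\theta_\gamma(1)}.$$
The matrices $\mathsf L_0$ and $\mathsf C_0$ are stochastic. So the same identity holds for $\mathsf L_0^j\phi_s$, and hence for its limit. On $\alpha$ this limit is a constant $\bar\phi_\alpha(s)=\bar\phi_\alpha(1-s)$.

For $v,v'\in\alpha$ put $\Psi_s=\exp(-\bar\phi_\alpha(s))\,m^{(s)}_v\otimes m^{(s)}_{v'}$. Evaluated at $s$, it satisfies
$$\Psi_s[e,e']=\theta_\gamma(0)\theta_\gamma(1)\,\Psi_s[\bar e,\bar e'],\qquad\Psi_s^\sharp(\xi,\xi')=\exp(-\bar\phi_\alpha(s))\,w_s(\xi)w_s(\xi')>0 .$$
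Take $\rho_e=\theta_\gamma(0)\theta_\gamma(1)$. Expand $\Psi_s$ in the $m_i\otimes m_j$, replacing $\Delta$ by its multiplier. The coefficient vector $f(s)$ is continuous, and $f(s)=f(1-s)$.

The matrix defining $\mathcal S_\rho$ has the form $Z_0+yZ_1$, with $Z_0,Z_1$ over $\mathcal R$. It kills $f(s)$, and by symmetry so does $Z_0+y^{-1}Z_1$. Hence $Z_0f=Z_1f=0$. Put this system in Smith normal form over $\mathcal R$. The coordinates of $f$ complementary to $\mathcal S_\rho$ vanish for all but finitely many $s$, and so for all $s$ by continuity. Thus each $f(s)$ is the value at $s$ of an element of $\mathcal S_\rho$, and $(\star)$ holds. ∎

### 4.4. Proof of Theorem 4.1

*The bound.* Let $\Sigma$ consist of the primes of $K_0$ dividing $N$, together with one prime from each narrow ray class modulo $N$. For $\mathfrak p\in\Sigma$, choose $t_{\mathfrak p}\in K_0$ that generates a positive power of $\mathfrak p$ and is congruent to $1$ modulo the part of $N$ prime to $\mathfrak p$. Choose $D$ larger than the order of each $t_{\mathfrak p}^2$ at every prime of every $K_v$.

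Run Proposition 4.5 for all colorings and all non-split $\mathfrak p\in\Sigma$. Choose $R_0$ that bounds $d(o,go)$ on the supports of all the resulting kernels, and also bounds the numbers in Lemma 4.2(1).

Suppose $g$ moves $o$ by at most $R_0$ at the primes above $\Sigma$, and fixes $o$ at the others. Then $g$ conjugates a congruence subgroup of computable level into $\mathrm{PSL}_2(\mathcal O_v)$, so its degree is computably bounded. Let $B_0$ exceed this bound and that of Lemma 2.1. If all $\Lambda_v$ are discrete, Theorem 3.1 applies. So assume the second alternative of Proposition 4.3.

*Removing the primes outside $\Sigma$.* Choose sides $e_0$ of $M$ and $e_0'$ of $M'$, and $A_0\in\mathcal G(e_0,e_0')$. There are finitely many $\mathfrak q\in\mathcal P\setminus\Sigma$ with $|A_0|_{\mathfrak q}\ne1$. For each, choose $\mathfrak q'\in\Sigma$ in the same ray class, and $t\equiv1 \pmod N$ with $(t)=\mathfrak q'\mathfrak q^{-1}$. The prime $\mathfrak q'$ is non-split, because the discriminants divide $N$.

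For each cusp $e$, split $\mathcal O_v^2$ as its intersection with the line $c_e$ plus a complement. Let $g_{t,e}$ act by $t$ on the first summand and trivially on the second. Its derivative at $c_e$ is $t$.

We claim that at *every* cusp its derivative lies in $\langle t\rangle\mathcal G$. Put $\mathcal O'=\mathcal O_v[1/\mathfrak q]$, and let the coordinates of $z\in K_v^2\setminus0$ generate the $\mathcal O'$-ideal $\mathfrak a$. For some integer $j$, the vector $z'=t^{-j}g_{t,e}z$ also generates $\mathfrak a$, and $z'\equiv z$ modulo $N\mathfrak a$.

Choose $\zeta,\zeta_0\in(\mathfrak a^{-1})^{\oplus2}$ with $\det(z,\zeta)=\det(z',\zeta_0)=1$, and put $\zeta'=\zeta-(\det(z',\zeta)-1)\zeta_0$. The matrix $h=(z',\zeta')(z,\zeta)^{-1}$ lies in $\mathrm{SL}_2(\mathcal O')$ and is congruent to $1$ modulo $N$. By Lemma 4.2 it lies in $\Lambda_v$. Since $h^{-1}g_{t,e}$ fixes the cusp $[z]$ with derivative $t^{2j-1}$, the claim follows.

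Let $Z$ be the group generated by these $t$. Enlarge $\mathcal G$ to the groupoid $\mathcal G^+$ generated by it and all the $g_{t,e}$. By the claim,
$$\mathcal G^+(e,e')=Z\,\mathcal G(e,e')=\mathcal G^+(\bar e,\bar e').$$
The colors are unchanged, and free cusps still go to free cusps. Lemmas 2.5 and 4.2 hold for $\mathcal G^+$, with the same proofs. Its set $\mathcal P^+$ of flexible primes consists of $\mathcal P$ and the $\mathfrak q'$. After multiplying $A_0$ by an element of $Z$, we have $|A_0|_{\mathfrak q}=1$ for all $\mathfrak q\in\mathcal P^+\setminus\Sigma$.

*The solution.* For $\mathfrak p\in\mathcal P^+\cap\Sigma$, Proposition 4.5 succeeded for the coloring of $\mathcal G$; let $\Phi_{\mathfrak p}$ be its output. For $\mathfrak p\in\mathcal P^+\setminus\Sigma$, let $\Phi_{\mathfrak p}$ be the indicator of the stabilizer of $o$. Its integrals are $1$ when the Jacobian is $1$, and $0$ otherwise.

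For $v$ in $M$ and $v'$ in $M'$, put $\Phi=\prod_{\mathfrak p\in\mathcal P^+}\Phi_{\mathfrak p}$ on $\mathcal G^+(v,v')$. By Lemma 4.2(1), it is supported on states of degree at most $B_0$.

The group $W_e$, now taken for $\mathcal G^+$, contains an $\mathcal O_v$-lattice and is invariant under $D_e$. By Lemma 4.2 it is dense in the restricted product of the $V_{e,\mathfrak p}$ over $\mathcal P^+$. It is bounded at the other primes, and integral at almost all of them. So $W_e/H_e$ maps onto the quotient of this restricted product by the closure of $H_e$, with finite kernel. Lemma 2.5 becomes
$$\omega(e,e',A)=\frac{b(e)}{|A|}\prod_{\mathfrak p\in\mathcal P^+}\int_{V_{e,\mathfrak p}}\Phi_{\mathfrak p}(gu)\,du,$$
with $b(e)>0$. By Definition 4.4, $\omega(\varepsilon)=\rho(e)\,\omega(\bar\varepsilon)$ for some $\rho(e)>0$.

Finally we show that $\omega\ne0$. Let $\mathfrak p\in\mathcal P^+\cap\Sigma$. The matrix acting by $t_{\mathfrak p}$ on $c_{e_0}$ and by $t_{\mathfrak p}^{-1}$ on its complement lies in the congruence subgroup of Lemma 4.2. So we may multiply $A_0$ by powers of $t_{\mathfrak p}^2$ without affecting other primes.

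Do this so that an element $g$ with derivative $A_0$ has $|\langle g^{-1}o,c_{e_0}\rangle|=j\le D$. The horosphere through $g^{-1}o$ contains vertices at each distance $j,j+2,j+4,\dots$ from $o$. Since $\Phi_{\mathfrak p}$ has depth at least $D$, its integral is positive. Hence $\omega(e_0,e_0',A_0)>0$, and the second part of Lemma 2.3 completes the proof. ∎

## 5. The algorithm

**Theorem 5.1.** *There is an algorithm which, given two triangulated compact 3-manifolds, decides whether their fundamental groups are commensurable.*

### 5.1. One-ended groups

The cases of §2.2 are recognizable and are not commensurable with the others. So put $M,M'$ in standard form.

List the hyperbolic states of degree at most the bound of Lemma 2.1, or at most $B_0$ if all pieces are arithmetic. There are then finitely many candidates for $\bar{\mathcal G}$. For each, decide whether there is a positive rational equitable $x$. After expanding the coefficients in a basis over $\mathbb Q$, this is a linear program. If such an $x$ exists, choose one.

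Now take as unknowns the coefficients of the listed hyperbolic states, and the weights of the admissible isometric types in each isometric state. Ask for a non-zero non-negative solution of (2.1) in which the weights in each state are balanced. This is a finite rational linear program.

If one of these programs is feasible, the groups are commensurable by Lemmas 2.3 and 2.4. If the groups are commensurable, one of them is feasible by Proposition 4.3 and Theorems 3.1 and 4.1.

### 5.2. Free products

The finite groups form one commensurability class, and so do the two-ended groups. A 3-manifold group with infinitely many ends is residually finite. So a search finds a finite-index subgroup
$$G=G_1*\dots*G_m*F_k,\qquad k\ge1,$$
with each $G_i$ one-ended. Put $\eta(G)=m+k-1>0$.

Call a class of one-ended groups *rigid* if isomorphic finite-index subgroups of a member always have the same index. A rigid class has a volume, multiplicative in the index and unique up to scale. Ratios of volumes are computable, by searching for a common subgroup.

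By Corollary 3.2, the groups in standard form are rigid. So are the hyperbolic, surface and $\widetilde{\mathrm{SL}}_2$ classes. In each remaining class, every member has a finite-index subgroup that is a product with $\mathbb Z$ or a torus bundle group, and this embeds in itself with arbitrarily large index. The following criterion goes back to Whyte [Wh].

**Proposition 5.2.** *Two such groups $G,G'$ are commensurable if and only if the same classes occur among their one-ended factors, and for each rigid class*
$$\frac1{\eta(G)}\sum\mathrm{vol}(G_i)=\frac1{\eta(G')}\sum\mathrm{vol}(G'_j),$$
*where the sums run over the factors in that class.*

*Proof.* In a subgroup of index $n$, the factor $G_i$ is replaced by subgroups whose indices sum to $n$, and $\eta$ is multiplied by $n$. Necessity follows from the uniqueness of the free product decomposition.

Conversely, choose for each class a group $\Gamma$ that embeds with finite index in all the factors of that class. If the class is not rigid, choose $\Gamma$ so that it embeds with arbitrarily large index. Take sufficiently divisible $n,n'$ with $n\eta(G)=n'\eta(G')$. Let each $G_i$ act on $n$ points, and each $G'_j$ on $n'$ points, with all stabilizers isomorphic to the relevant $\Gamma$.

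In a rigid class $G_i$ has $n\,\mathrm{vol}(G_i)/\mathrm{vol}(\Gamma)$ orbits, so the totals for $G$ and $G'$ agree. In a non-rigid class, mixing two indices makes the number of orbits $n$ times any sufficiently small positive rational number fixed in advance. So we can make these totals agree too.

Let the free factors act transitively. The point stabilizers in $G$ and $G'$ then have the same one-ended factors and the same $\eta$, so they are isomorphic. ∎

By §5.1 this criterion is decidable. This proves Theorem 5.1. ∎
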